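\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PHom}{PHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\mmod}{mod}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\bT}{\overline{\mathcal T}}
\newcommand{\bF}{\overline{\mathcal F}}
\newcommand{\bt}{\bar t}

\begin{document}

\title[The semi-invariant complex of an algebra]{The semi-invariant complex of a finite-dimensional algebra, and a rigid--tame--wild trichotomy}
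\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Igusa, Orr, Todorov and Weyman attached to an acyclic quiver a simplicial complex that maps injectively onto a dense subset of a sphere. For Dynkin quivers they showed that its codimension one skeleton is the union of the supports of semi-invariants. We construct such a complex for every finite-dimensional algebra. It maps bijectively onto the whole sphere, and its rational cones are unimodular. Supports of semi-invariants determine the rational points of its skeleta in every codimension. This determines the TF equivalence class of every $g$-vector.

We then prove that the dimension of the moduli spaces of $\theta$-semistable modules is zero, grows linearly, or grows quadratically, according as the $g$-vector $\theta$ is rigid, tame but not rigid, or wild. Saturation holds at $\theta$ for all modules exactly when $\theta$ is tame, and $g$-tame algebras are $E$-tame.
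\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}
Let $k$ be an algebraically closed field of any characteristic, and let $A$ be a basic finite-dimensional $k$-algebra with simple modules $S_1,\dots,S_n$. Modules are finite-dimensional left modules unless stated otherwise. Put $K_0=K_0(\mmod A)=\ZZ^n$. A \emph{weight} is a homomorphism $\theta\colon K_0\to\RR$. Integral weights, or \emph{$g$-vectors}, are identified with differences of projective modules by $[P](M)=\dim\Hom(P,M)$.

Let $\cT_\theta$ (resp.\ $\bT_\theta$) consist of the modules all of whose nonzero quotients have $\theta>0$ (resp.\ $\theta\ge0$). Let $\cF_\theta$ (resp.\ $\bF_\theta$) consist of those all of whose nonzero submodules have $\theta<0$ (resp.\ $\theta\le 0$). Then $(\cT_\theta,\bF_\theta)$ and $(\bT_\theta,\cF_\theta)$ are torsion pairs \cite[\S3.1]{BKT}. Two weights are \emph{TF equivalent} if they give the same two torsion pairs \cite{As}. The \emph{$\theta$-semistable} modules form the abelian category $\cW_\theta=\bT_\theta\cap\bF_\theta$, whose simple objects are the \emph{$\theta$-stable} modules. Put
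\[
D(V)=\{\theta: V\in\cW_\theta\},\qquad h_\theta(M)=\max_{L\subseteq M}\theta(L).
\]
Up to positive multiples, the integral points of $D(V)$ form the support of the determinantal virtual semi-invariant of $V$; see (Q1) below.

A \emph{presentation of class $\theta$} is a map $f\colon P_1\to P_0$ of projectives with $[P_0]-[P_1]=\theta$. Write $C_f=\coker f$. The map $\Hom(f,M)$ has kernel $\Hom(C_f,M)$; call its cokernel $E(f,M)$. Following \cite{DF}, put
\[
\hom(\theta,M)=\min_f\dim\Hom(C_f,M),\qquad E(\theta,\eta)=\min_{f,g}\dim E(f,C_g),
\]
where $f$ has class $\theta$ and $g$ has class $\eta$. An integral weight $\theta$ is \emph{rigid} if $E(f,C_f)=0$ for some $f$ of class $\theta$. It is \emph{tame} if $E(\theta,\theta)=0$, and \emph{wild} otherwise. The rigid weights are the integral points of the \emph{$g$-fan}, which consists of the cones of two-term presilting complexes. The algebra is \emph{$E$-tame} if all integral weights are tame, and \emph{$g$-tame} if the $g$-fan is dense.

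\subsection{Previous results}
For an acyclic quiver, Igusa, Orr, Todorov and Weyman used the virtual generic decomposition to construct a simplicial complex and a continuous injection of it onto a dense subset of $S^{n-1}$ \cite[\S7.4]{IOTW}. Their main theorem \cite[\S8.1]{IOTW} says that, for Dynkin quivers, the $(n-2)$-skeleton is the union of the supports $D(V)$. The strongest later results known to me are the following.

\begin{itemize}
\item The relatively open cones of the $g$-fan are TF classes. An integral weight lies in no $D(V)$ with $V\ne0$ exactly when it is interior to an $n$-dimensional cone of the $g$-fan (Asai \cite{As}, building on \cite{BST}).
\item Broomhead, Pauksztello, Ploog and Woolf \cite[Theorems A, B]{BPPW} embed the $g$-fan in a complete fan of closed strictly convex cones, the \emph{heart fan}.
\item Derksen and Fei \cite{DF} extended the generic decomposition to all algebras. For hereditary and $E$-tame algebras, Asai and Iyama \cite[Theorem 1.3]{AI} showed that the TF class of an integral weight is the open cone on its generic summands. They conjectured this for all algebras, using the summands of all multiples of the weight. That cone is simplicial \cite{HY}, but Yan and Zhu \cite{YZ} recently showed that it can be smaller than the TF class.
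\item Mousavand and Paquette \cite{MP}, extending Pfeifer's result for $E$-tame algebras \cite{Pf}, recently proved that a non-rigid integral weight $\theta$ yields infinitely many $\vartheta$-stable modules of one dimension. Their weight is $\vartheta=(\dim B)\theta-\theta(B)[A]$ for a certain brick $B$, and need not be proportional to $\theta$.
\item If $\theta$ is tame, then $\hom(\theta,M)=h_\theta(M)$ for all $M$; this follows from \cite[Theorem 1.5]{AI}. For general $\theta$, this saturation property holds after replacing $\theta$ by a multiple that depends on $M$ \cite{Fei,AI}.
\end{itemize}

\subsection{New results}
Call weights $\theta,\eta$ \emph{compatible} if $h_{\theta+\eta}=h_\theta+h_\eta$. Call $\theta\neq0$ \emph{prime} if $\theta=\eta+\eta'$ with $\eta,\eta'$ compatible forces $\eta,\eta'\in\RR_{\ge0}\theta$. Both notions depend only on rays (Lemma \ref{compat}). Let $\Sigma(A)$ be the simplicial complex whose simplices are the finite sets of pairwise compatible prime rays. A \emph{cone of $\Sigma(A)$} is the cone spanned by a simplex, possibly the empty one.

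\begin{main}\label{A}
\begin{enumerate}
\item The rays of each simplex of $\Sigma(A)$ are linearly independent, and every real weight lies in the relative interior of exactly one cone of $\Sigma(A)$. Thus radial projection is a continuous bijection $|\Sigma(A)|\to S^{n-1}$. The closure of every TF class is a cone of $\Sigma(A)$.
\item Let $\theta$ be an integral weight in the relative interior of the $r$-dimensional cone $\sigma$ of $\Sigma(A)$. Then $\sigma$ is spanned by part $\theta_1,\dots,\theta_r$ of a basis of $\Hom(K_0,\ZZ)$. The TF class of $\theta$ is $\sum_j\RR_{>0}\theta_j$. The subgroup of $K_0$ generated by the $\theta$-semistable modules is
\[
\{d\in K_0:\theta_1(d)=\dots=\theta_r(d)=0\}.
\]
\item In particular, for $1\le r\le n$, a rational ray lies in the $(r-1)$-skeleton of $\Sigma(A)$ if and only if it lies in $D(V_1)\cap\dots\cap D(V_{n-r})$ for some modules $V_i$ with linearly independent dimension vectors.
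\end{enumerate}
\end{main}

For a path algebra, the complex of \cite{IOTW} is the subcomplex on the rational vertices, by \cite[Theorem 1.3]{AI}. For a Dynkin quiver and $r=n-1$, part (3) is the main theorem of \cite{IOTW}, since both sets are then finite unions of rational cones. Part (2) replaces the disproved conjecture of Asai and Iyama. In the example of \cite{YZ}, a weight $w$ has two prime summands although all its multiples are generically indecomposable.

Let $\cM(d,\theta)$ be King's moduli space of $\theta$-semistable modules of dimension vector $d$. Let $s_\theta(d)$ be the dimension of its stable locus, or $0$ if that locus is empty. Writing $|d|$ for the total dimension, put
\[
p_\theta(N)=\max_{|d|\le N}\dim\cM(d,\theta).
\]

\begin{main}\label{B}
Let $\theta$ be an integral weight.
\begin{enumerate}
\item If $\theta$ is rigid, then $p_\theta=0$.
\item If $\theta$ is tame and not rigid, then $cN\le p_\theta(N)\le N$ for some $c>0$ and all large $N$. Moreover $\max_d s_\theta(d)=1$.
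\item If $\theta$ is wild, then $cN^2\le p_\theta(N)\le(\dim A)N^2$ for some $c>0$ and all large $N$. Moreover $s_\theta(d)\ge c|d|^2$ for infinitely many $d$.
\end{enumerate}
\end{main}

Part (1) is known. Parts (2) and (3) sharpen the existence theorem of \cite{MP}: the stable families exist for the given weight $\theta$, and their dimensions detect whether $\theta$ is tame or wild. We also determine exactly when saturation holds for all modules.

\begin{main}\label{C}
For an integral weight $\theta$, the following are equivalent.
\begin{enumerate}
\item[(a)] $\theta$ is tame.
\item[(b)] $\ell\theta$ is tame for some integer $\ell\ge1$.
\item[(c)] $\hom(\theta,M)=h_\theta(M)$ for all modules $M$.
\item[(d)] There is an integer $\ell\ge1$ with $\hom(\ell\theta,M)=\ell h_\theta(M)$ for all modules $M$.
\end{enumerate}
\end{main}

The new content is that each of (b), (c) and (d) implies (a).

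\begin{maincor}\label{D}
The algebra $A$ is $E$-tame if and only if $s_\theta(d)\le1$ for all integral $\theta$ and all $d$. Every $g$-tame algebra is $E$-tame.
\end{maincor}

We do not settle Demonet's conjecture that an infinite $g$-fan always misses an integral weight, nor whether $E$-tame algebras are $g$-tame.

\subsection{Method}
We use the heart cones of \cite{BPPW} and show that they are lattice cones. They are therefore simplicial, by an argument familiar from Choquet theory. For integral $\theta$, the tilted heart modulo $\cW_\theta$ is a length category. Passing to such a quotient is an idea from Crawley-Boevey's theory of characters \cite{CB}. The simple objects of the quotient give the $\theta_j$, and their endomorphism rings control the moduli spaces.

\section{Quoted results and conventions}

Write $tM\subseteq\bt M$ for the torsion submodules of $M$ with respect to $\cT_\theta$ and $\bT_\theta$. Then $\bt M/tM\in\cW_\theta$. Write $M^*$ for the $k$-dual of $M$.

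For $f$ of class $\theta$ we have
\begin{equation}\label{euler}
\dim\Hom(C_f,M)-\dim E(f,M)=\theta(M).
\end{equation}
Since $\Hom(C_f,-)$ is left exact, this gives $\hom(\theta,M)\ge h_\theta(M)$. Since $E(f,-)$ is right exact, $E(f,M)=0$ implies $M\in\bT_\theta$.

Let $\PHom(\theta)=\Hom(P_1,P_0)$, where $[P_0]-[P_1]=\theta$ and $P_0,P_1$ have no common summand. By Gaussian elimination, a general element of any other presentation space of class $\theta$ is isomorphic to the direct sum of an element of $\PHom(\theta)$ and an identity map \cite{IOTW,DF}. So the minima defining $\hom$ and $E$ are attained on dense open subsets of the spaces $\PHom$ and their products.

If $f$ has class $\ell\theta$ and $\theta(V)=0$, put $c_f(V)=\det\Hom(f,V)$. Besides textbook facts, we use three results. In the first two, $\theta$ is integral.

\begin{enumerate}
\item[(Q1)] (\cite{Fei}, \cite[Theorem 1.5]{AI}.) A module $V$ is $\theta$-semistable if and only if $\Hom(f,V)$ is invertible for some $\ell\ge1$ and some $f$ of class $\ell\theta$.
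\item[(Q2)] (\cite{Ki}.) The variety $\cM(d,\theta)$ is projective and is a good quotient of the semistable locus of the module variety. Its points correspond to direct sums of $\theta$-stable modules, and its stable locus is open. It is $\operatorname{Proj}$ of a graded ring of semi-invariants, in which $c_f$ has degree $\ell$ when $f$ has class $\ell\theta$.
\item[(Q3)] (The regularity lemma of \cite{IQS}.) Let $\mathcal B$ be a linear space of matrices over $k$, and let $\ell\geq1$ be invertible in $k$. The maximal rank in $\mathcal B\otimes M_\ell(k)$ is divisible by $\ell$.
\end{enumerate}

Applying (Q1) to a direct sum, we can find one $c_f$ that is nonzero at any given finite set of points of $\cM(d,\theta)$. Also, $\cM(d,\theta)$ is covered by the images of finitely many products of stable loci under the direct sum morphisms. Hence
\begin{equation}\label{ps}
p_\theta(N)\le N\max_{0<|d|\le N}\frac{s_\theta(d)}{|d|}.
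\end{equation}

\section{The simplicial complex}

Let $(\cT,\cF)$ be a torsion pair in $\mmod A$. Let $\cH_\cT\subseteq D^b(\mmod A)$ consist of the complexes $X$ with $H^0X\in\cT$, $H^{-1}X\in\cF$, and no other cohomology. It is the heart of a bounded $t$-structure \cite{HRS}, hence an abelian category with Grothendieck group $K_0$.

The \emph{heart cone} $C(\cT)$ is the set of weights that are nonnegative on $\cH_\cT$. It is a closed convex cone containing no line. A weight lies in it exactly when it is nonnegative on $\cT$ and nonpositive on $\cF$. Thus
\begin{equation}\label{cone}
C(\cT)=\{\theta:\cT_\theta\subseteq\cT\subseteq\bT_\theta\}.
\end{equation}
Let $\theta\in C(\cT)$, and let $M'$ be the $\cT$-torsion submodule of $M$. Every $L\subseteq M$ satisfies $\theta(L)\le\theta(L\cap M')\le\theta(M')$, because $L/(L\cap M')\in\cF$ and $M'/(L\cap M')\in\cT$. Therefore
\begin{equation}\label{hlin}
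h_\theta(M)=\theta(M').
\end{equation}
In particular $h_\theta(M)=\theta(tM)=\theta(\bt M)$.

\begin{lem}\label{compat}
\begin{enumerate}
\item A set of weights is pairwise compatible if and only if it lies in some $C(\cT)$.
\item If $\eta_1,\dots,\eta_s$ are pairwise compatible and their sum $\theta$ lies in $C(\cT)$, then every $\eta_i$ lies in $C(\cT)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Weights in one heart cone are compatible by \eqref{hlin}. Conversely, let $\theta,\eta$ be compatible and let $M\in\cT_\theta$. A submodule of $M$ maximizing $\theta+\eta$ maximizes both $\theta$ and $\eta$. The only submodule maximizing $\theta$ is $M$. So $M$ maximizes $\eta$, that is, $M\in\bT_\eta$. By \eqref{cone}, a pairwise compatible set $S$ therefore lies in $C(\bigcap_{\eta\in S}\bT_\eta)$.

(2) All the $\eta_j$ lie in some $C(\cT')$. A nonzero module in $\cT_{\eta_i}$ lies in $\cT'$, so $\theta$ is positive on it. Hence $\cT_{\eta_i}\subseteq\cT_\theta\subseteq\cT$. Dually $\cF_{\eta_i}\subseteq\cF_\theta\subseteq\cF$, which gives $\cT\subseteq\bT_{\eta_i}$.
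\end{proof}

\begin{prop}\label{simplicial}
Every heart cone $C(\cT)$ is spanned by linearly independent rays.
\end{prop}

\begin{proof}
For $\alpha,\beta\in C(\cT)$ and $X\in\cH_\cT$, put
\[
(\alpha\wedge\beta)(X)=\inf\sum_i\min\{\alpha(X_i/X_{i-1}),\ \beta(X_i/X_{i-1})\},
\]
where the infimum is over all finite filtrations $0=X_0\subseteq\dots\subseteq X_m=X$ in $\cH_\cT$. Refining a filtration does not increase the sum. By Schreier's theorem, any two filtrations have refinements with the same factors up to order.

So for a subobject $X'\subseteq X$, the infimum can be computed on filtrations passing through $X'$. Hence $\alpha\wedge\beta$ is additive on short exact sequences, and is a weight. Clearly $\alpha\wedge\beta$, $\alpha-\alpha\wedge\beta$ and $\beta-\alpha\wedge\beta$ lie in $C(\cT)$. If $\alpha$ and $\beta$ span different extremal rays, then $\alpha\wedge\beta$ lies on both rays and is zero.

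For nonnegative reals, $\min(a+a',b)\le\min(a,b)+\min(a',b)$. Together with Schreier's theorem this gives
\[
(\alpha+\alpha')\wedge\beta\le\alpha\wedge\beta+\alpha'\wedge\beta\quad\text{on }\cH_\cT.
\]
A linear relation among extremal rays can be written as $\sum\alpha_i=\sum\beta_j$, where the $\alpha_i,\beta_j$ are nonzero vectors on pairwise different extremal rays. Call the common value $\gamma$. Then $\gamma=\gamma\wedge\gamma\le\sum_{i,j}\alpha_i\wedge\beta_j=0$ on $\cH_\cT$, so both sums are empty. Thus the extremal rays are linearly independent. A closed convex cone containing no line is spanned by its extremal rays.
\end{proof}

For a weight $\theta$, let $\cH_\theta$ be the heart of the torsion pair $(\bT_\theta,\cF_\theta)$. Every $X\in\cH_\theta$ has a filtration whose factors, from the bottom, are
\begin{equation}\label{filt}
(H^{-1}X)[1]\in\cF_\theta[1],\qquad tH^0X\in\cT_\theta,\qquad H^0X/tH^0X\in\cW_\theta.
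\end{equation}

\begin{lem}\label{TF}
A weight $\eta$ is TF equivalent to $\theta$ if and only if it vanishes on $\cW_\theta$ and is positive on all other objects of $\cH_\theta$.
\end{lem}

\begin{proof}
Necessity follows from \eqref{filt}. Conversely, the condition makes $\eta$ positive on the nonzero modules of $\cT_\theta$, negative on those of $\cF_\theta$, and zero on $\cW_\theta$. So $\eta\ge0$ on $\bT_\theta$ and $\eta\le0$ on $\bF_\theta$. Thus each of the four classes attached to $\theta$ is contained in the corresponding class for $\eta$. This forces the torsion pairs to be equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
(1) By Lemma \ref{compat}, the prime rays in $C(\cT)$ are exactly its extremal rays. So the simplices of $\Sigma(A)$ are exactly the sets of extremal rays of a single heart cone. They are linearly independent by Proposition \ref{simplicial}.

Every weight $\theta$ lies in $C(\bT_\theta)$, and hence in the relative interior of one of its faces. If $\theta$ is a positive combination of the rays of any simplex, those rays lie in $C(\bT_\theta)$ by Lemma \ref{compat}(2). Linear independence now gives uniqueness. Radial projection is continuous on each closed simplex, hence on $|\Sigma(A)|$ with the weak topology.

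By Lemma \ref{TF}, the TF class of $\theta$ lies in the face
\[
\sigma_\theta=\{\eta\in C(\bT_\theta):\eta(\cW_\theta)=0\}
\]
and contains $\sigma_\theta+\RR_{>0}\theta$. Its closure is therefore $\sigma_\theta$.

(2) Let $\theta$ be integral. It is additive and nonnegative on $\cH_\theta$, and vanishes exactly on $\cW_\theta$. So $\cW_\theta$ is a Serre subcategory, and we can form
\[
\cQ=\cH_\theta/\cW_\theta.
\]
On nonzero objects of $\cQ$, the additive function $\theta$ takes positive integer values. Hence every object of $\cQ$ has finite length, and $K_0(\cQ)$ is free on the simple objects. The localization sequence
\begin{equation}\label{loc}
K_0(\cW_\theta)\longrightarrow K_0\longrightarrow K_0(\cQ)\longrightarrow0
\end{equation}
is exact \cite[Theorem II.6.4]{We}. So there are finitely many simple objects, say $Z_1,\dots,Z_r$.

Let $\theta_j(X)$ be the multiplicity of $Z_j$ in the image of $X$ in $\cQ$. By \eqref{loc}, the map $(\theta_1,\dots,\theta_r)\colon K_0\to\ZZ^r$ is surjective, and its kernel is generated by the semistable modules. In particular the $\theta_j$ are part of a basis of $\Hom(K_0,\ZZ)$.

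A weight $\eta$ vanishing on $\cW_\theta$ equals $\sum_j\eta(Z_j)\theta_j$. Therefore $\sigma_\theta=\sum\RR_{\ge0}\theta_j$, and by Lemma \ref{TF} the TF class of $\theta$ is $\sum\RR_{>0}\theta_j$. This set contains $\theta$, so $\sigma=\sigma_\theta$.

(3) By (2), the dimension vectors of the $\theta$-semistable modules span a space of dimension $n-\dim\sigma$.
\end{proof}

\section{Division rings and the growth of moduli}

In this section and the next, $\theta$ is integral. We write $\cH,\cW,p$ for $\cH_\theta,\cW_\theta,p_\theta$, and keep the notation $\cQ,Z_j,\theta_j$. Each $\Delta_j=\End_\cQ(Z_j)$ is a division $k$-algebra.

We use the standard description of a Serre quotient \cite[Chapter III]{Ga}. A morphism of $\cH$ vanishes in $\cQ$ exactly when its image is in $\cW$. It is invertible in $\cQ$ exactly when its kernel and cokernel are in $\cW$. Every morphism $X\to Y$ of $\cQ$ comes from a morphism $X'\to Y/Y'$ of $\cH$ with $X/X',Y'\in\cW$. Finitely many morphisms of $\cQ$ with source $X$ can be written as $v_is^{-1}$, with $v_i$ and a common $s$ in $\cH$.

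Call $X\in\cH$ \emph{reduced} if $\Hom_\cH(X,\cW)=0$. In that case $\Hom_\cH(X,Y)\to\Hom_\cQ(X,Y)$ is injective for all $Y$. Quotients of reduced objects are reduced. The first two steps of \eqref{filt} give every $X$ a reduced subobject $X^\circ$ with $X/X^\circ\in\cW$. The function
\[
\delta(X)=\dim H^0X-\dim H^{-1}X
\]
is additive on $\cH$ and equals the dimension on $\cW$. So $\delta(X^\circ)\le\delta(X)$.

Fix a reduced object $Z$ that is simple in $\cQ$, and put $\Delta=\End_\cQ(Z)$. A \emph{model} is a reduced object $L$ together with an isomorphism $\iota\colon L\to Z$ in $\cQ$. We regard $Z$ as a model with $\iota=1$. A nonzero morphism in $\cH$ between two models is invertible in $\cQ$. Its target is reduced, so \emph{it is an epimorphism whose kernel is a semistable module}.

The next lemma links $\Delta$ to the moduli spaces.

\begin{lem}\label{system}
If $L,L'$ are models and $\Hom_\cH(L,L')\neq0$, then
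\[
\dim\Hom_\cH(L,L')\le1+p\bigl(\delta(L)-\delta(L')\bigr).
\]
\end{lem}

\begin{proof}
Put $U=\Hom_\cH(L,L')$, $d=[L]-[L']$ and $q=\dim\cM(d,\theta)$. Each nonzero $u\in U$ has a semistable kernel $V_u$ of dimension vector $d$.

There are presentations $f_0,\dots,f_q$, whose classes are positive multiples of $\theta$, such that the $c_{f_i}$ have no common zero on $\cM(d,\theta)$. Indeed, by (Q1) each can be chosen nonzero at a point of every irreducible component of the common zero set of its predecessors.

Regard $f=f_i$ as a complex $P_f$ in degrees $-1,0$, and put
\[
H_f(X)=\bigoplus_{a\in\ZZ}\Hom_{D^b}(P_f,X[a]).
\]
The space $H_f(L)$ is finite-dimensional. It is nonzero, because its Euler characteristic is a positive multiple of $\theta(L)>0$. If $c_f(V_u)\ne0$, then $H_f(V_u)=0$, so $H_f(u)\colon H_f(L)\to H_f(L')$ is invertible.

Discard those $f_i$ for which $H_{f_i}(L)$ and $H_{f_i}(L')$ have different dimensions. For the others, $u\mapsto\det H_{f_i}(u)$ is a form of positive degree on $U$. These forms number at most $q+1$, and their only common zero is the origin. Hence $\dim U\le q+1$.
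\end{proof}

Say that a morphism $y$ of $\cQ$ with source $Z$ is \emph{defined on} the model $(L,\iota)$ if $y\iota$ comes from $\cH$. Any finitely many such morphisms are defined on a common model: take a common denominator $s\colon X\to Z$ and restrict it to $X^\circ$. For a nonzero finite-dimensional subspace $V\subseteq\Delta$, put
\[
\rho(V)=\min\{\delta(L)-\delta(Z):\text{all elements of $V$ are defined on the model }L\}.
\]
This is a nonnegative integer, it is monotone in $V$, and $\rho(k)=0$. Angle brackets below denote $k$-linear spans.

\begin{lem}\label{cost}
\begin{enumerate}
\item For each $y\in\Delta$ there is a constant $a_y$ such that $\rho(V+kyv)\le\rho(V)+a_y$ for all $V$ and all $v\in V$.
\item For each $x\in\Delta$ there is an integer $b\ge 1$ such that, for all $V$ and all $m\ge0$,
\[
\dim\langle x^iv:0\le i\le m,\ v\in V\rangle\le1+p\bigl(bm+\rho(V)\bigr).
\]
\end{enumerate}
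\end{lem}

\begin{proof}
(1) Choose a model $L_y$ on which $1$ and $y$ are defined, by morphisms $s,y'\colon L_y\to Z$. Put $a_y=\dim\ker s$. Let $L$ be a model attaining $\rho(V)$. Form the fibre product $X$ of $v\colon L\to Z$ and $s$.

The projection $X\to L$ is an epimorphism with kernel $\ker s$. It makes $X^\circ$ a model on which $V$ is defined, and $\delta(X^\circ)\le\delta(L)+a_y$. The element $yv$ is defined on $X^\circ$ by the other projection followed by $y'$.

(2) Since $Z$ is reduced, we can write $x=\pi^{-1}x'$, where $\pi\colon Z\to Z/W$ is the projection, $W\in\cW$, and $x'\colon Z\to Z/W$ is in $\cH$. Put $b=\max(1,\dim W)$.

We construct models $(B_m,\iota_m)$ with $\delta(B_m)\ge\delta(Z)-bm$, and morphisms $\varphi_0,\dots,\varphi_m\colon Z\to B_m$ of $\cH$ with $\iota_m\varphi_i=x^i$. Start with $B_0=Z$ and $\varphi_0=1$. Given $B_m$, put $B_{m+1}=B_m/\varphi_m(W)$ and compose the old $\varphi_i$ with the projection. Then $\varphi_m$ induces $\bar\varphi_m\colon Z/W\to B_{m+1}$, and we take $\varphi_{m+1}=\bar\varphi_mx'$.

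If $(L,\iota)$ attains $\rho(V)$, then every $x^iv$ lies in $\iota_m\Hom_\cH(L,B_m)\iota^{-1}$. Apply Lemma \ref{system}, using that $p$ is nondecreasing.
\end{proof}

\begin{lem}\label{fg}
$\Delta$ is finitely generated as a division $k$-algebra.
\end{lem}

\begin{proof}
Let $I=A^*$ be the injective cogenerator, and put $\Lambda=\Hom_\cQ(Z,\bt I)$. This is a finite-dimensional right $\Delta$-space, since $\bt I$ has finite length in $\cQ$. It carries a commuting left action of $\End_A(I)=A^{\mathrm{op}}$. For a model $L$, the elements defined on $L$ form an $A^{\mathrm{op}}$-submodule
\[
\Lambda_L\cong\Hom_\cH(L,\bt I)=\Hom_A(H^0L,I)=(H^0L)^*.
\]
Every finite subset of $\Lambda$ lies in some $\Lambda_L$.

Suppose $\Lambda=0$. Then $\delta(L)\le0$ for all models, so $\rho$ is bounded. Lemma \ref{cost}(2) with $m=0$ shows that $\Delta$ is finite-dimensional, so $\Delta=k$.

Suppose $\Lambda\ne0$. If $\Lambda_L\ne0$, the quotient $H^0L$ of $L$ is nonzero and reduced, hence nonzero in $\cQ$. As $L$ is simple in $\cQ$, we get $(H^{-1}L)[1]\in\cW$. Thus $H^{-1}L=0$, and $L$ is a module.

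We claim that every nonzero $A^{\mathrm{op}}$-endomorphism $\psi$ of $\Lambda$ is injective. Take any model $L$ with $\psi(\Lambda_L)\ne0$, and a model $L'$ with $\psi(\Lambda_L)\subseteq\Lambda_{L'}$. The restriction of $\psi$ is dual to a nonzero module map $L'\to L$. This is an epimorphism of $\cH$ whose kernel is a module, so it is surjective. Hence $\psi$ is injective on $\Lambda_L$. Such $\Lambda_L$ cover $\Lambda$, which proves the claim. In particular $\Lambda$ is an indecomposable $A^{\mathrm{op}}$-module, possibly of infinite dimension.

Choose a $\Delta$-basis $(e_i)$ of $\Lambda$. Let $\Delta_0$ be the division subalgebra generated by the matrix entries of a $k$-basis of $A^{\mathrm{op}}$. Then $\Lambda_0=\bigoplus e_i\Delta_0$ is an $A^{\mathrm{op}}$-submodule. We have $\Lambda=\bigoplus_z\Lambda_0z$, where $z$ runs through a left $\Delta_0$-basis of $\Delta$. Indecomposability gives $\Delta=\Delta_0$.
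\end{proof}

\begin{prop}\label{growth}
Suppose $\Delta\ne k$. Then $p(N)\ge cN$ for some $c>0$ and all large $N$. Moreover, either $\Delta$ is the function field of a curve over $k$, or $p(N)\ge cN^2$ for some $c>0$ and all large $N$.
\end{prop}

\begin{proof}
Choose $x\in\Delta\setminus k$. It is transcendental over $k$; put $K=k(x)\subseteq\Delta$. Lemma \ref{cost}(2) with $V=k$ gives $p(bm)\ge m$. This proves the first assertion.

Assume that no quadratic lower bound holds. Then:
\begin{itemize}
\item[($*$)] There is no infinite sequence $v_0,v_1,\dots$ in $\Delta$ that is left linearly independent over $K$ and satisfies $\rho\langle v_0,\dots,v_m\rangle=O(m)$.
\end{itemize}
Indeed, for such a sequence the elements $x^iv_j$ with $0\le i,j\le m$ would be independent over $k$. Lemma \ref{cost}(2) would give $p(Cm)\ge m^2$ for a constant $C$ and all $m\ge1$, which is a quadratic lower bound.

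Let $y\in\Delta$ be nonzero. By Lemma \ref{cost}(1),
\[
\rho\langle y,yx,\dots,yx^m\rangle\le\rho\langle x^j,yx^j:0\le j\le m\rangle\le ma_x+(m+1)a_y.
\]
By ($*$), some $yx^e$ is a left $K$-combination of the $yx^j$ with $j<e$. Multiplying this relation on the right by powers of $x$ shows that $\sum_jKyx^j$ is a finite-dimensional left $K$-space. Right multiplication by a nonzero polynomial in $x$ is an injective $K$-linear endomorphism of this space, hence bijective. So this space is the whole $K$-bimodule $KyK$ generated by $y$.

By Lemma \ref{fg}, choose a finite set $Y$ generating $\Delta$ as a division algebra. Let $y_1,\dots,y_s$ be a left $K$-basis of $\sum_{y\in Y}KyK$. Start with $v_0=1$. As long as some $y_lv_j$ lies outside the left $K$-span of the elements already chosen, take it as the next element. Each step increases $\rho$ by at most $\max_la_{y_l}$. So the process stops, by ($*$).

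Let $R=\sum_jKv_j$ be the final span. For $y\in Y$ we have
\[
yKv_j\subseteq\sum_lKy_lv_j\subseteq R.
\]
Thus $R$ contains the subring $\Delta'$ generated by $K$ and $Y$. This subring is a domain of finite left dimension over $K$. Right multiplication by any of its nonzero elements is therefore bijective, so $\Delta'$ is a division ring. Hence $\Delta'=\Delta$.

Right multiplication now embeds $\Delta^{\mathrm{op}}$ in a matrix ring over $K$. So $\Delta$ satisfies a polynomial identity. By Kaplansky's theorem, it is finite-dimensional over its centre $F$. The field $F(x)$ is finite over $K$, so $F$ has transcendence degree at most one over $k$. By Tsen's theorem its Brauer group is trivial, so $\Delta=F$. Thus $\Delta$ is a finite field extension of $k(x)$.
\end{proof}

\section{Saturation and tameness}

Call $\theta$ \emph{saturated} if $\hom(\theta,M)=h_\theta(M)$ for all modules $M$. A field written as a subscript denotes extension of scalars.

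\begin{prop}\label{fields}
If every $\Delta_j$ is $k$ or the function field of a curve, then $\theta$ is saturated. If every $\Delta_j$ is $k$, then $\theta$ is rigid.
\end{prop}

\begin{proof}
The functor $M\mapsto\bt M$ from $\mmod A$ to $\cH$ is the zeroth cohomology functor of the tilted $t$-structure. Modules have no negative cohomology for that $t$-structure. So the functor is left exact, and it remains so with values in $\cQ$. Every $\bt M$ thus embeds in a power of $\bt(A^*)$. In particular, the Loewy lengths in $\cQ$ of all the $\bt M$ are bounded by some $e\ge1$.

The length category $\cQ$ is the category of finite length objects of a locally finite Grothendieck category \cite[Chapter II]{Ga}. In that category, let $J_j$ be the $e$-th term of the socle series of the injective hull of $Z_j$. The functor $\Hom(-,J_j)$ is exact on objects of Loewy length at most $e$. Restriction to the socle is a surjection
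\[
\End(J_j)\longrightarrow\Delta_j.
\]
Its kernel is nilpotent, since its elements lower the socle filtration.

This surjection has a $k$-algebra section. That is clear if $\Delta_j=k$. Otherwise $\Delta_j=k(C)$ for a smooth affine curve $C$. The kernel of the multiplication $\Delta_j\otimes_k\Delta_j\to\Delta_j$ is a localization of the invertible ideal of the diagonal in $C\times C$. So $\Delta_j$ has projective dimension at most one as a bimodule, and its second Hochschild cohomology vanishes for all coefficients. Hence every nilpotent extension of $\Delta_j$ splits; compare \cite{CQ}.

Through the section, $\Hom(\bt M,J_j)$ is a $\Delta_j$-space. By exactness, its dimension is $\theta_j(\bt M)$. Choose a field $\Omega\supseteq k$ with $k$-embeddings of all the $\Delta_j$, taking $\Omega=k$ if they all equal $k$. Put
\[
\Psi(M)=\bigoplus_j\bigl(\Omega\otimes_{\Delta_j}\Hom(\bt M,J_j)\bigr)^{\oplus\theta(Z_j)}.
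\]
Then $\dim_\Omega\Psi(M)=\theta(\bt M)=h_\theta(M)$. As a functor of the right module $M^*$, the space $\Psi(M)$ is $k$-linear and right exact. So $\Psi(M)\cong M^*\otimes_AG$ for the finite-dimensional $A_\Omega$-module $G=\Psi(A^*)$. Taking $\Omega$-duals gives
\begin{equation}\label{G}
\dim_\Omega\Hom_{A_\Omega}(G,M_\Omega)=h_\theta(M)\qquad\text{for all }M\in\mmod A.
\end{equation}

Let $\gamma$ be the class of a minimal presentation of $G$, and let $I_i$ be the injective hull of $S_i$. Minimality and \eqref{G} give
\[
\gamma(S_i)=\dim_\Omega\Hom(G,S_{i,\Omega})-\dim_\Omega\Ext^1(G,S_{i,\Omega})=h_\theta(I_i)-h_\theta(I_i/S_i).
\]
Submodules of $I_i/S_i$ lift to submodules of $I_i$ containing $S_i$, so the right side is at least $\theta(S_i)$. Adding a summand $P\to0$, we obtain a presentation $f$ over $A_\Omega$ of class $\theta$ with cokernel $G$.

Fix $M$. The rank of $\Hom(f',M)$ at a general $k$-point $f'$ of this presentation space is at least its rank at the $\Omega$-point $f$. So $\hom(\theta,M)\le h_\theta(M)$. The reverse inequality always holds, and $\theta$ is saturated.

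Now let $\Omega=k$. By \eqref{G}, $\Hom(G,G/tG)=0$, so $G=tG$. Hence $\dim\Hom(G,G)=h_\theta(G)=\theta(G)$. By \eqref{euler}, $E(f,C_f)=0$.
\end{proof}

The next proof is a F{\o}lner set argument in a field of rational functions.

\begin{prop}\label{folner}
If $\theta$ is saturated, then it is tame.
\end{prop}

\begin{proof}
Let $K=k(x_1,\dots,x_s)$ be the function field of $\PHom(\theta)$. Let $G$ be the $A_K$-module presented by the generic point. Saturation says that
\begin{equation}\label{G2}
\dim_K\Hom_{A_K}(G,M_K)=h_\theta(M)\qquad\text{for all }M\in\mmod A.
\end{equation}
For modules over $A_K$, we evaluate $\theta$ on the dimension vector over $K$. We claim that $\theta(Y)\ge0$ for every $A_K$-quotient $Y$ of a finite power of $G$.

Suppose $\theta(Y)<0$, and put $Y^\vee=\Hom_K(Y,K)$. Choose a right $A$-submodule $U_0\subseteq Y^\vee$ that is finite-dimensional over $k$ and spans $Y^\vee$ over $K$. Let $R_m\subseteq K$ be the space of polynomials of degree at most $m$, and put $U_m=R_mU_0$. This is again an $A$-submodule.

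Let $e_i\in A$ be a primitive idempotent for $S_i$, and put $d_i=\dim_KY^\vee e_i$. Choose a $K$-basis of $Y^\vee e_i$ inside $U_0e_i$. In these coordinates,
\[
R_m^{\,d_i}\subseteq U_me_i\subseteq(q^{-1}R_{m+a})^{d_i}
\]
for a nonzero polynomial $q$ and an integer $a$, both independent of $m$. Since $\dim R_{m+a}/\dim R_m\to1$, we get $\dim_kU_me_i/\dim R_m\to d_i$. So for large $m$, the module $M=U_m^*$ has $\theta(M)<0$.

Then $M''=M/tM$ is nonzero and $h_\theta(M'')=0$. The inclusion $(M'')^*\subseteq U_m\subseteq Y^\vee$ induces a nonzero map $(M'')^*\otimes_kK\to Y^\vee$. Its $K$-dual is a nonzero map $Y\to M''_K$. So $\Hom(G,M''_K)\ne0$, which contradicts \eqref{G2}. This proves the claim.

A quotient of $G_{\overline K}$ is defined over a finite extension $K'$ of $K$. By restriction of scalars it gives a quotient of $G^{[K':K]}$ with a proportional dimension vector. So $G_{\overline K}$ has no quotient with $\theta<0$.

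The presentations in $\PHom(\theta)$ whose cokernel has a quotient with $\theta<0$ form a closed set. Indeed, the submodules of $P_0$ of each dimension vector form a projective variety, and only finitely many dimension vectors occur. We have shown that this closed set misses the generic point. Hence $C_g\in\bT_\theta$ for some $k$-point $g$.

Saturation gives $\hom(\theta,C_g)=h_\theta(C_g)=\theta(C_g)$. By \eqref{euler}, $E(f,C_g)=0$ for some $f$ of class $\theta$.
\end{proof}

\begin{prop}\label{curves}
If $\theta$ is tame, then $s_\theta(d)\le1$ for all $d$. If $\theta$ is rigid, then $p=0$.
\end{prop}

\begin{proof}
Let $\theta$ be tame and $\ell\ge1$. Taking direct sums shows that $\ell\theta$ is tame. So a general $g\in\PHom(\ell\theta)$ has $C_g\in\bT_\theta$. A stable module $V$ with $c_g(V)=0$ satisfies $\Hom(C_g,V)\ne0$. It is therefore a simple quotient of $C_g/tC_g$ in $\cW$. Thus $c_g$ vanishes at only finitely many stable points.

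Let $B$ be an irreducible component of the stable locus of $\cM(d,\theta)$ with $\dim B>0$, and let $\overline B$ be its closure. By (Q1), choose $\ell$ and a general $g$ such that $c_g$ vanishes identically neither on $B$ nor on any irreducible component of $\overline B\setminus B$.

By (Q2), the zero set of $c_g$ in $\overline B$ is nonempty and has pure dimension $\dim B-1$. None of its components lies in $\overline B\setminus B$, since it would then be a component of that set. So the finitely many zeros in $B$ are dense in the zero set. Hence $\dim B=1$.

Now suppose $E(f,C_f)=0$ with $f$ of class $\theta$. Every nonzero quotient $Y$ of $C_f$ has $E(f,Y)=0$, so $\theta(Y)=\dim\Hom(C_f,Y)>0$. Thus $C_f\in\cT_\theta$, and $c_f$ has no zero on $\cM(d,\theta)$. This variety is then both affine and projective, so it is finite.
\end{proof}

\section{Proofs of Theorems \ref{B} and \ref{C} and Corollary \ref{D}}

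\begin{proof}[Proof of Theorems \ref{B} and \ref{C}]
Let (F) be the statement that every $\Delta_j$ is $k$ or the function field of a curve. Propositions \ref{fields}, \ref{folner} and \ref{curves}, inequality \eqref{ps}, and Proposition \ref{growth} give, in this order,
\[
\text{(F)}\Rightarrow\theta\text{ saturated}\Rightarrow\theta\text{ tame}\Rightarrow s_\theta\le1\Rightarrow p_\theta(N)\le N\text{ for all }N\Rightarrow\text{(F)}.
\]
So these five conditions are equivalent. The category $\cQ$, and hence (F), is unchanged when $\theta$ is replaced by $\ell\theta$. This proves Theorem \ref{C}.

Theorem \ref{B}(1) is part of Proposition \ref{curves}. If $\theta$ is not rigid, some $\Delta_j$ differs from $k$, by Proposition \ref{fields}. Proposition \ref{growth} then gives a linear lower bound for $p_\theta$, and \eqref{ps} shows that $s_\theta$ is not identically zero. With the chain above, this proves Theorem \ref{B}(2).

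If $\theta$ is wild, (F) fails. So $p_\theta(N)\ge cN^2$ for large $N$, by Proposition \ref{growth}. The upper bound holds because a module of dimension at most $N$ is given by $\dim A$ matrices of that size. By \eqref{ps}, for each large $N$ there is $d$ with $0<|d|\le N$ and $s_\theta(d)\ge cN|d|$. Then $s_\theta(d)\ge c|d|^2$. Also $s_\theta(d)\ge cN$, so infinitely many different $d$ occur. This proves Theorem \ref{B}(3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
The first assertion follows from Theorem \ref{B}. For the second, let $\theta$ be wild. We show that it is not in the closure of the $g$-fan.

Let $\ell,\ell'$ be distinct primes that are invertible in $k$. Choose $f\in\PHom(\ell\theta)$ and $g\in\PHom(\ell'\theta)$ attaining $E(\ell\theta,\ell'\theta)$. We have $\PHom(\ell\theta)=\PHom(\theta)\otimes M_\ell(k)$, and $f$ maximizes the rank of $\Hom(-,C_g)$ on this space. So $\ell$ divides $\dim E(f,C_g)$, by (Q3).

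Put $T=\coker\Hom_A(f,A)$. Then $E(f,C_g)\cong T\otimes_AC_g=\coker(T\otimes_Ag)$. Applying (Q3) in the variable $g$ shows that $\ell'$ divides its dimension too. This dimension is nonzero: otherwise direct sums would make $\ell\ell'\theta$ tame, contrary to Theorem \ref{C}. Therefore
\begin{equation}\label{gap}
E(\ell\theta,\ell'\theta)\ge\ell\ell'.
\end{equation}

Put $\|\alpha\|=\sum_i|\alpha(S_i)|$. The function $E$ is subadditive in each variable, and $E(\alpha,\beta)\le(\dim A)\|\alpha\|\|\beta\|$. Let $\eta$ be a rational point of the $g$-fan, and choose $m\ge 1$ with $m\eta$ integral. Then $m\eta$ is rigid. Write
\[
\ell\theta=\lfloor\ell/m\rfloor\,m\eta+\varepsilon_\ell,\qquad\|\varepsilon_\ell\|\le\ell\|\theta-\eta\|+m\|\eta\|,
\]
and similarly for $\ell'$. Since $E(m\eta,m\eta)=0$, subadditivity gives
\[
E(\ell\theta,\ell'\theta)\le(\dim A)\bigl(\ell'\|\varepsilon_\ell\|\|\theta\|+\ell\|\eta\|\|\varepsilon_{\ell'}\|\bigr).
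\]
Combine this with \eqref{gap}, divide by $\ell\ell'$, and let $\ell,\ell'\to\infty$. We obtain
\[
1\le(\dim A)\,\|\theta-\eta\|\,\bigl(\|\theta\|+\|\eta\|\bigr).
\]
So the rational points of the $g$-fan stay away from $\theta$. They are dense in the $g$-fan, so $A$ is not $g$-tame.
\end{proof}

\end{document}
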